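\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[mathscr]{euscript}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\newcommand{\scT}{\mathscr{T}}
\newcommand{\scL}{\mathscr{L}}
\newcommand{\scM}{\mathscr{M}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\mfr}{\mathfrak{r}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\ot}{\otimes}
\newcommand{\kos}{/\!\!/}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\tmf}{\mathrm{tmf}}
\DeclareMathOperator{\Hom}{Hom}
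\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\loct}{loc^\otimes}
\DeclareMathOperator{\coloch}{coloc^{hom}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cosupp}{cosupp}

\begin{document}
\title{Stratification and costratification for compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every compact Lie group, we classify the localizing ideals and the colocalizing hom-ideals of modules over complex and real equivariant $K$-theory. Both correspond to the subsets of the spectrum of the representation ring. We prove the analogous classification for representations of compact Lie groups over noetherian rings, over even ring spectra with regular homotopy, and over $\mathrm{ko}$ and $\tmf_{(p)}$. The main tool is a descent theorem for cohomological stratification and costratification that needs no prior knowledge of the Balmer spectrum.
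\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a finite group $G$ and a field $k$, Benson--Iyengar--Krause \cite{BIK11b,BIK12} showed that subsets of $\Spec H^*(G,k)$ classify both the localizing ideals and the colocalizing hom-ideals of $\mathrm{K}(\mathrm{Inj}\,kG)$. The frameworks of Verdasanis \cite{Ver} and Barthel--Castellana--Heard--Sanders \cite{BCHS} reduce classifications of this kind to a minimality condition at each point, which then has to be proved in each example. The geometry behind the theorem for finite groups is due to Quillen \cite{Qui}, and its counterpart in $K$-theory to Segal \cite{SegR}. Both worked with arbitrary compact Lie groups. This paper establishes the two classifications in that generality, with ring spectra as coefficients.

We call a tensor-triangulated category \emph{bistratified} if it is noetherian and is both stratified and costratified by the graded endomorphism ring of its unit; see Definition~\ref{defn:bistrat}.

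\begin{thmA}
Let $G$ be a compact Lie group. The categories of modules over $\KU_G$ and over $\KO_G$ in genuine $G$-spectra are bistratified. Thus their localizing ideals and their colocalizing hom-ideals correspond bijectively to the subsets of $\Spec R(G)$ and of $\Spec RO(G)$, respectively, and these spaces are their Balmer spectra.
\end{thmA}

For a space $X$ and a commutative ring spectrum $R$, put $\Rep(X,R)=\Ind\Fun(X,\Perf R)$. If $G$ is finite and $k$ is a field, then $\Rep(BG,k)$ is $\mathrm{K}(\mathrm{Inj}\,kG)$.

\begin{thmB}
Let $G$ be a compact Lie group and let $X=Z_{hG}$ be the Borel construction of a finite $G$-CW complex, for instance $X=BG$. Let $R$ be one of the following:
\begin{enumerate}[\rm(a)]
\item a commutative ring spectrum with $\pi_*R$ even, noetherian and regular;
\item a commutative noetherian ring;
\item $\mathrm{ko}$, $\KO$, $\tmf_{(p)}$, or any ring spectrum as in Definition~\ref{defn:virt}.
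\end{enumerate}
Then $\Rep(X,R)$ is bistratified. Thus its localizing ideals and its colocalizing hom-ideals correspond bijectively to the sets of homogeneous primes of $R^*(X)$. The same holds for the category of modules over the cochain algebra $R^X$.
\end{thmB}

The closest earlier work is that of Barthel--Castellana--Heard--Naumann--Pol \cite{BCHNP}. For \emph{finite} groups, they stratify the modules over equivariant $K$-theory and over Borel-equivariant Lubin--Tate theory, using that the geometric fixed points of these theories have regular coefficients. For finite groups and discrete coefficient rings, see \cite{Bar,BBIKP}. Mod $p$ cochains on $BG$ were stratified by Benson--Greenlees \cite{BG} when $\pi_0G$ is a $p$-group, and in general in \cite{BCHV}. Cochains of infinite discrete groups are studied by Castellana--G\'omez \cite{CG}. To our knowledge, Theorem~A is new for general compact Lie groups, and parts (a) and (c) of Theorem~B are new in this generality even for finite groups. Our proofs use none of these earlier classifications, nor Quillen's stratification theorem.

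Section~\ref{sec:prelim} recalls support and cosupport and proves two lemmas on noetherian categories.

Section~\ref{sec:descent} contains the general results. Theorem~\ref{thm:descent} says that, among noetherian categories, being bistratified descends along any finite descendable family of functors that is module-finite on coefficient rings. Earlier descent theorems for stratification \cite{BCHV,BCHNPS} ask for additional information on the induced map of spectra or on the functors. Homological stratification descends in general \cite{BHSZ}, but its parameter space can be larger than the Balmer spectrum \cite{BHR}. Our observation is that two distinct minimal ideals over one prime would split the corresponding idempotent, and this idempotent is indecomposable.

In Section~\ref{sec:tori}, we reduce from compact Lie groups to tori. We pass from a torus to its closed subgroups one circle at a time, and then descend along a flag manifold. Regularity is therefore needed only for the torus, and geometric fixed points play no role.

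Sections~\ref{sec:K} and~\ref{sec:rep} prove Theorems~A and~B, respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
A \emph{big tt-category} $\scT$ is the homotopy category of a presentably symmetric monoidal stable $\infty$-category that is rigidly-compactly generated. We write $1$ for its unit and $[-,-]$ for its internal-hom. We set
\[
H^*_c(X)=\Hom^*_\scT(c,X),\qquad H^*(X)=H^*_1(X),\qquad S_\scT=H^*(1).
\]
A \emph{colocalizing hom-ideal} is a colocalizing subcategory closed under all functors $[W,-]$. The localizing ideal $\loct(X)$ is the localizing subcategory generated by the objects $W\ot X$. The colocalizing hom-ideal $\coloch(X)$ is the colocalizing subcategory generated by the objects $[W,X]$. In both cases compact $W$ suffice.

A \emph{geometric functor} $f^*$ is a coproduct-preserving tt-functor between big tt-categories. By \cite[\S 2]{BDS}, there are adjunctions $f^*\dashv f_*\dashv f^!$ and isomorphisms
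\begin{equation}\label{eq:proj}
\begin{gathered}
f_*(f^*X\ot Y)\cong X\ot f_*Y,\\
f_*[f^*X,Y]\cong[X,f_*Y],\qquad f_*[Y,f^!X]\cong[f_*Y,X].
\end{gathered}
\end{equation}
In particular, $f_*$ preserves products and coproducts. If $f_*$ preserves compact objects, then $f^*$ preserves products \cite[Theorem 3.3]{BDS}.

Commutative algebra is understood in the graded sense. Thus elements, primes, localizations, completions and lengths are all homogeneous, and $\Spec$ denotes the set of homogeneous primes.

\subsection{Support and cosupport}
We call $\scT$ \emph{noetherian} if the ring $S=S_\scT$ is noetherian and $H^*(c)$ is finitely generated over $S$ for every compact object $c$. Assume this for the rest of the section.

For $a\in S$, let $X\kos a$ be the cone of $a$ acting on $X$. If $a$ acts nilpotently on $X$, then $X\in\thick(X\kos a)$. For a prime $\mfp$ with generators $a_1,\dots,a_m$, set
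\[
1\kos\mfp=1\kos a_1\ot\cdots\ot 1\kos a_m,\qquad K(\mfp)=(1\kos\mfp)_\mfp.
\]
Elements of $\mfp$ act nilpotently on $K(\mfp)$ and all other elements act invertibly.

Let $\Gamma_\mfp1$ be the tensor-idempotent of \cite{BIK08}. The support of $X$ consists of the primes with $\Gamma_\mfp1\ot X\neq0$, and the cosupport of those with $[\Gamma_\mfp1,X]\ne0$. Write $\Gamma_\mfp\scT$ and $\Lambda^\mfp\scT$ for the essential images of $\Gamma_\mfp1\ot-$ and $[\Gamma_\mfp1,-]$. Finally, let $E(\mfp)$ be the injective hull of $S/\mfp$, and define $I_\mfp$ by
\[
\Hom^*_\scT(-,I_\mfp)\cong\Hom^*_S(H^*(-),E(\mfp)).
\]
We use the following facts from \cite{BIK08,BIK11a,BIK12}.
\begin{enumerate}[\rm(F1)]
\item $\Gamma_\mfp\scT$ is non-zero and consists of the objects $X$ for which $H^*_c(X)$ is $\mfp$-local and $\mfp$-torsion for all compact $c$. The objects $K(\mfp)\ot c$ are compact generators of $\Gamma_\mfp\scT$. In particular $\Gamma_\mfp\scT=\loct(K(\mfp))$, and $K(\mfp)\ot X\ne0$ for $0\neq X\in\Gamma_\mfp\scT$.
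\item $\Lambda^\mfp\scT$ is a colocalizing hom-ideal of $\mfp$-local objects. It contains every $\mfp$-local object on which the elements of $\mfp$ act nilpotently. Moreover, $[K(\mfp),X]\neq0$ for $0\ne X\in\Lambda^\mfp\scT$.
\item $\Lambda^\mfp\scT=\coloch([K(\mfp),I_\mfp])$; see \cite[Proposition 5.4]{BIK12}.
\item If $\supp X$ is a finite set of pairwise incomparable primes, then $X\cong\bigoplus_\mfp\Gamma_\mfp1\ot X$.
\end{enumerate}

\begin{defn}\label{defn:bistrat}
A big tt-category $\scT$ is \emph{bistratified} if it is noetherian and, for every $\mfp\in\Spec S_\scT$, the localizing ideal $\Gamma_\mfp\scT$ and the colocalizing hom-ideal $\Lambda^\mfp\scT$ are minimal.
\end{defn}

\begin{rem}\label{rem:consequences}
The local-to-global principle and its colocal version hold for the action of $S_\scT$; see \cite[\S 7]{BIK11a} and \cite[\S 8]{BIK12}. Hence a bistratified category is stratified and costratified in the sense of these papers and of \cite{Ver}. That is, support and cosupport give bijections
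\[
\{\text{localizing ideals}\}\cong\{\text{subsets of }\Spec S_\scT\}\cong\{\text{colocalizing hom-ideals}\}.
\]
For all $X$ and $Y$, one then has
\[
\supp(X\ot Y)=\supp X\cap\supp Y,\qquad\cosupp[X,Y]=\supp X\cap\cosupp Y
\]
by \cite[Theorem 7.3]{BIK11a} and \cite[Theorem 9.5]{BIK12}. Moreover, $\Spc(\scT^{\mathrm c})\cong\Spec S_\scT$ and every smashing ideal is compactly generated \cite[Corollary 7.11 and Theorem 9.11]{BHS}.
\end{rem}

\subsection{Two lemmas}
An object $y$ has \emph{finite length at $\mfp$} if $H^*_c(y)$ is an $S_\mfp$-module of finite length for every compact $c$. Such objects lie in $\Gamma_\mfp\scT$, and $K(\mfp)$ is an example.

\begin{lem}\label{lem:finite-length}
Suppose that $\Gamma_\mfp\scT$ is minimal. If $y\neq0$ has finite length at $\mfp$, then $\coloch(y)=\Lambda^\mfp\scT$.
\end{lem}

\begin{proof}
Put $D=[-,I_\mfp]$, so that $H^*_c(DX)\cong\Hom^*_S(H^*_{c^\vee}(X),E(\mfp))$. By Matlis duality, $Dy$ is non-zero and has finite length at $\mfp$.

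Every non-zero class in $H^*_c(y)$ is detected by a map from $y$ to a suspension of $D(c^\vee)$, and such a map factors through $y\to DDy$. So $y\to DDy$ is injective on each $H^*_c$. Comparing lengths, it is an isomorphism.

It follows that $y\cong D(\Gamma_\mfp1\ot Dy)\cong[\Gamma_\mfp1,y]$ lies in $\Lambda^\mfp\scT$. By minimality, $K(\mfp)\in\loct(Dy)$. Applying $D$ gives $DK(\mfp)\in\coloch(y)$, and we conclude by (F3).
\end{proof}

The computation in the next proof is standard; compare \cite{BIKP}. For related connectedness results, see \cite{San}.

\begin{lem}\label{lem:indec}
The object $\Gamma_\mfp1$ is indecomposable.
\end{lem}

\begin{proof}
Choose elements $a_1,\dots,a_m$ of even degree that generate $\mfp$ up to radical. The $S$-module $M=\End^*(\Gamma_\mfp1)$ is obtained by applying the functors
\[
X\mapsto\operatorname{holim}_k X\kos a_i^k
\]
to $1_\mfp$ in succession and then taking $H^*$. When $H^*(X)$ has bounded $a_i$-power torsion, the $i$th functor replaces $H^*(X)$ by its $a_i$-adic completion. Completions of noetherian rings are noetherian, so this applies at every step. Hence $M$ is the $\mfp$-adic completion of $S_\mfp$.

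Suppose that $M=M'\oplus M''$. As $M/\mfp M$ is a simple $S_\mfp$-module, we may assume that $M''=\mfp M''$. Then $M''\subseteq\bigcap_k\mfp^kM=0$. So $M$ is indecomposable, and therefore so is $\Gamma_\mfp1$.
\end{proof}

\section{Ascent and descent}\label{sec:descent}

\subsection{Regular coefficients}
Our base case is the following proposition. Its localizing half is due to Dell'Ambrogio--Stanley \cite{DS}, and the other half has the same proof.

\begin{prop}\label{prop:regular}
Suppose that $\scT$ is generated by $1$ and that $S_\scT$ is even, noetherian and regular. Then $\scT$ is bistratified.
\end{prop}

\begin{proof}
We have $\scT\simeq\Mod(A)$ for a commutative ring spectrum $A$, and $\scT$ is noetherian. Fix $\mfp$, and let $\kappa$ be the Koszul object over $A_\mfp$ on a regular system of parameters. Then $\thick(\kappa)=\thick(K(\mfp))$. By \cite[Proposition 3.1]{Str}, $\kappa$ is a ring object in $\scT$. Since $H^*(\kappa)$ is a graded field, every $\kappa$-module is a coproduct of suspensions of $\kappa$.

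If $0\ne X\in\Gamma_\mfp\scT$, then $\kappa\ot X$ is a non-zero $\kappa$-module, so $\kappa\in\loct(X)$. Thus $\Gamma_\mfp\scT$ is minimal. If $0\neq X\in\Lambda^\mfp\scT$, then $[\kappa,X]$ is a non-zero $\kappa$-module, so $\kappa\in\coloch(X)$. Now apply Lemma~\ref{lem:finite-length}.
\end{proof}

\subsection{Ascent}
The next argument is modeled on the passage between a group algebra and its Koszul complex in \cite{BIK11b}.

\begin{prop}\label{prop:ascent}
Let $f^*\colon\scT\to\scT'$ be a geometric functor such that $f_*$ preserves compact objects and $f^*f_*Y\in\thick(Y)$ for all $Y\in\scT'$. If $\scT$ is bistratified, then so is $\scT'$.
\end{prop}

\begin{proof}
For compact $c\in\scT'$, the $S_\scT$-module $H^*(c)=H^*(f_*c)$ is finitely generated. So $\scT'$ is noetherian. Let $\mfq$ be a prime of $S_{\scT'}$ and let $\mfp$ be its contraction to $S_\scT$. Elements of $\mfp$ act nilpotently on $K(\mfq)$, and the other elements of $S_\scT$ act invertibly. Hence
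\begin{equation}\label{eq:kos}
K(\mfq)\in\thick(K(\mfq)\ot f^*K(\mfp)).
\end{equation}

Let $0\ne Y\in\Gamma_\mfq\scT'$. After tensoring $Y$ with a compact object, we may assume that $H^*(Y)\ne0$. Then $f_*Y$ is non-zero, and it lies in $\Gamma_\mfp\scT$ by (F1). Thus $K(\mfp)\in\loct(f_*Y)$, whence
\[
f^*K(\mfp)\in\loct(f^*f_*Y)\subseteq\loct(Y).
\]
By \eqref{eq:kos}, $\loct(Y)=\Gamma_\mfq\scT'$.

Let $0\neq Y\in\Lambda^\mfq\scT'$. After replacing $Y$ by $[c\ot K(\mfq),Y]$ for a suitable compact $c$, we may assume that $H^*(Y)\neq0$ and that the elements of $\mfq$ act nilpotently on $Y$. Then $f_*Y$ is a non-zero object of $\Lambda^\mfp\scT$ by (F2), so $K(\mfp)\in\coloch(f_*Y)$. The functor $f^*$ preserves products and internal-homs out of compact objects. Therefore
\[
f^*K(\mfp)\in\coloch(f^*f_*Y)\subseteq\coloch(Y).
\]
In particular, $f^*K(\mfp)$ is $\mfq$-local. The modules $H^*_c(f^*K(\mfp))$ have finite length over $(S_\scT)_\mfp$, so $f^*K(\mfp)$ has finite length at $\mfq$. It is non-zero by \eqref{eq:kos}. Lemma~\ref{lem:finite-length} gives $\coloch(Y)=\Lambda^\mfq\scT'$.
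\end{proof}

\subsection{Descent}

\begin{thm}\label{thm:descent}
Let $\scT$ be noetherian and put $S=S_\scT$. Suppose that for each $\mfp\in\Spec S$ there are finitely many geometric functors $f_i^*\colon\scT\to\scT_i$ such that:
\begin{enumerate}[\rm(a)]
\item each $\scT_i$ is bistratified and $(S_{\scT_i})_\mfp$ is a finite $S_\mfp$-module;
\item $K(\mfp)$ lies in the thick subcategory generated by the objects $f_{i*}1\ot K(\mfp)\ot W$, where $W\in\scT$.
\end{enumerate}
Then $\scT$ is bistratified.
\end{thm}

Condition (b) holds for every $\mfp$ when $1$ lies in the thick ideal generated by the objects $f_{i*}1$.

\begin{proof}
Fix $\mfp$. By (a), the primes of $S_{\scT_i}$ over $\mfp$ are finite in number and pairwise incomparable. The support of $f_i^*K(\mfp)$ is contained in this set, so (F4) gives
\[
f_i^*K(\mfp)=\bigoplus_{\mfq\text{ over }\mfp}z_{i,\mfq},\qquad z_{i,\mfq}\in\Gamma_\mfq\scT_i.
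\]
The module $\End^*(z_{i,\mfq})$ is a summand of $H^*_c(z_{i,\mfq})$ for $c=f_i^*(1\kos\mfp)$, so it is $\mfq$-torsion. Thus the elements of $\mfq$ act nilpotently on $z_{i,\mfq}$, and (F2) gives
\begin{equation}\label{eq:complete}
z_{i,\mfq}\ot V\in\Lambda^\mfq\scT_i\qquad\text{for all }V\in\scT_i.
\end{equation}

Let $y_1,\dots,y_r$ be the objects $f_{i*}z_{i,\mfq}$. Since $H^*_c(f_{i*}-)=H^*_{f_i^*c}(-)$, condition (a) shows that they have finite length at $\mfp$. By (b) and \eqref{eq:proj},
\begin{equation}\label{eq:build}
K(\mfp)\in\thick(\,y_j\ot W\mid 1\le j\le r,\ W\in\scT\,).
\end{equation}

\emph{Step 1.} We claim that the following hold for every $y=y_j$ and every $X\in\scT$:
\begin{enumerate}[\rm(i)]
\item if $X\ot y\ne0$, then $y\in\loct(X)$;
\item if $X\ot y=0$, then $[X,y\ot W]=0$ for all $W\in\scT$;
\item if $[y,X]\neq0$, then $y\in\coloch(X)$.
\end{enumerate}
Write $y=f_*z$ with $f=f_i$ and $z=z_{i,\mfq}$.

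If $X\ot y\cong f_*(f^*X\ot z)$ is non-zero, then $f^*X\ot z$ is a non-zero object of the minimal ideal $\Gamma_\mfq\scT_i$. Hence $z$ lies in the localizing subcategory generated by the objects $f^*X\ot V$. Applying $f_*$ and \eqref{eq:proj} proves (i).

If $X\ot y=0$, then every map from $f^*(X\ot K(\mfp))$ to $f^*X\ot z$ vanishes, by adjunction. The target is a summand of the source, so $f^*X\ot z=0$. We may assume that $z\neq0$. Then $z$ generates $\Gamma_\mfq\scT_i$, and so $f^*X\ot\Gamma_\mfq1=0$. Therefore $[f^*X,-]$ vanishes on $\Lambda^\mfq\scT_i$. By \eqref{eq:complete},
\[
[X,y\ot W]\cong f_*[f^*X,z\ot f^*W]=0,
\]
which is (ii).

If $[y,X]\cong f_*[z,f^!X]$ is non-zero, then $[z,f^!X]$ is a non-zero object of the minimal hom-ideal $\Lambda^\mfq\scT_i$. By \eqref{eq:complete}, $z$ lies in the colocalizing subcategory generated by the objects $[V,f^!X]$. Applying $f_*$ and \eqref{eq:proj} proves (iii).

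\emph{Step 2.} We show that $\Gamma_\mfp\scT$ is minimal. Let $\scL_1,\dots,\scL_s$ be the distinct ideals among the $\loct(y_j)$, and put
\[
\scM_t=\thick(\,y_j\ot W\mid \loct(y_j)=\scL_t,\ W\in\scT\,).
\]
If $y_j$ and $y_k$ generate different ideals, then $y_j\ot y_k=0$ by (i). By (ii), there are then no non-zero maps between $\scM_t$ and $\scM_u$ for $t\neq u$. So \eqref{eq:build} yields a decomposition
\[
K(\mfp)=K_1\oplus\cdots\oplus K_s,\qquad K_t\in\scM_t.
\]
The objects $K_t\ot c$, with $c$ compact, are compact generators of $\Gamma_\mfp\scT$, and they are orthogonal for different values of $t$. Hence
\[
\Gamma_\mfp\scT=\loct(K_1)\times\cdots\times\loct(K_s).
\]
By Lemma~\ref{lem:indec}, the object $\Gamma_\mfp1$ lies in one factor, say the first. It generates $\Gamma_\mfp\scT$ as a localizing ideal, so the other factors vanish. Thus $K(\mfp)\in\scM_1$ and $\scL_1=\Gamma_\mfp\scT$.

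Now let $0\ne X\in\Gamma_\mfp\scT$. Since $X\ot K(\mfp)\neq0$, there is a $j$ with $\loct(y_j)=\scL_1$ and $X\ot y_j\ne0$. By (i), $\loct(X)=\Gamma_\mfp\scT$.

\emph{Step 3.} Let $0\ne X\in\Lambda^\mfp\scT$. Then $[K(\mfp),X]\ne0$, so $[y_j,X]\neq0$ for some $j$ by \eqref{eq:build}. By (iii), $\coloch(X)$ contains the non-zero object $y_j$, which has finite length at $\mfp$. Step~2 and Lemma~\ref{lem:finite-length} give $\coloch(X)=\Lambda^\mfp\scT$.
\end{proof}

\begin{cor}\label{cor:sub}
Let $f^*\colon\scT\to\scT'$ be a fully faithful geometric functor. If $\scT'$ is bistratified, then so is $\scT$. In particular, the category of modules over the endomorphism ring spectrum of the unit of $\scT'$ is bistratified.
\end{cor}

\begin{proof}
The category $\scT$ is noetherian, $S_\scT=S_{\scT'}$ and $f_*1\cong1$, so Theorem~\ref{thm:descent} applies. For the last assertion, take $\scT$ to be the localizing subcategory generated by $1$.
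\end{proof}

\section{Reduction to tori}\label{sec:tori}

Let $U=U(n)$ and let $\bbT$ be its diagonal torus. All subgroups are closed. We consider two kinds of families of big tt-categories $\scT(H)$, indexed by the subgroups $H\subseteq U$.
\begin{itemize}
\item \emph{The genuine case.} Here $R$ is a commutative orthogonal $U$-ring spectrum and $\scT(H)$ is the category of $R$-modules in genuine $H$-spectra.
\item \emph{The Borel case.} Here $R$ is a commutative ring spectrum and $\scT(H)=\Rep(BH,R)$.
\end{itemize}
For $L\subseteq H$, restriction $\Res^H_L$ is a geometric functor. We denote its right adjoint by $\Coind^H_L$. A finite $H$-CW complex $Z$ defines a compact object $1^Z\in\scT(H)$, the dual of $R\ot Z_+$. This construction commutes with restriction, and $\Coind_L^H1=1^{H/L}$.

\begin{lem}\label{lem:family}
In both cases the following hold.
\begin{enumerate}[\rm(a)]
\item Coinduction preserves compact objects.
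\item The object $1^Z$ lies in the thick subcategory generated by the objects $1^{H/L}$, where $H/L$ runs over the orbit types of the cells of $Z$.
\item Let $L\subseteq H\subseteq\bbT$ with $H/L$ a circle. Then $\Res^H_L\Coind_L^HY\in\thick(Y)$ for every $Y\in\scT(L)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) In the genuine case, coinduction sends the compact generators $1^{L/L'}$ to $1^{H/L'}$. In the Borel case, it is given on compact objects by right Kan extension along $BL\to BH$. This preserves perfect fibres, as $H/L$ is a finite complex.

(b) Use the skeletal filtration.

(c) In the Borel case, $BL\to BH$ is a principal circle bundle. Its pullback along itself is thus the projection $BL\times S^1\to BL$. By base change, $\Res\Coind Y$ is the limit of an $S^1$-indexed diagram with value $Y$. In other words, it is the fibre of an endomorphism of $Y$. This description is natural in compact $Y$, and so it extends to the Ind-completion.

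In the genuine case, represent $Y$ by a fibrant module. Then $\Coind Y=\map^L(H,Y)$, with $R$ acting by $(r\varphi)(h)=(h^{-1}r)\varphi(h)$. Choose a path $\gamma\colon[0,1]\to H$ that starts at the identity and lifts the standard parametrization of $H/L$. Put $l=\gamma(1)\in L$.

Let $PY$ be the spectrum of paths in $Y$, with $L$ acting pointwise and $R$ acting by $(r\varphi)(t)=(\gamma(t)^{-1}r)\varphi(t)$. As $H$ is abelian, this is an object of $\scT(L)$, and
\[
PY\to Y\times Y,\qquad\varphi\mapsto(\varphi(0),\,l\varphi(1))
\]
is $L$-equivariant and $R$-linear. It is a level fibration whose first component is an equivalence. Precomposition with $\gamma$ identifies $\Res\Coind Y$ with the pullback of this map along the diagonal of $Y$. Hence $\Res\Coind Y\in\thick(Y)$.
\end{proof}

The use of the flag manifold in the next proof goes back to Quillen \cite{Qui}; see also \cite{MNN}.

\begin{thm}\label{thm:tori}
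Suppose that $\scT(\bbT)$ is bistratified and that $1^{U/\bbT}\in\scT(U)$ is a non-empty finite sum of suspensions of $1$. Then $\scT(G)$ is bistratified for every subgroup $G\subseteq U$. Moreover, $H^*(c)$ is finitely generated over the noetherian ring $S_{\scT(U)}$ for every compact $c\in\scT(G)$.
\end{thm}

\begin{proof}
The ring $S_{\scT(\bbT)}=H^*(1^{U/\bbT})$ is noetherian, and it is free of finite positive rank over $S_{\scT(U)}$. So $S_{\scT(U)}$ is noetherian. For compact $c\in\scT(G)$, the module $H^*(c)=H^*(\Coind_G^Uc)$ is, up to a shift, a summand of
\[
H^*(1^{U/\bbT}\ot\Coind_G^Uc)=H^*(\Res^U_\bbT\Coind_G^Uc).
\]
The latter is finitely generated by Lemma~\ref{lem:family}(a). This proves the last assertion. In particular, every $\scT(G)$ is noetherian, and $S_{\scT(L)}$ is finite over $S_{\scT(G)}$ whenever $L\subseteq G$.

Let $A\subseteq\bbT$. The quotient $\bbT/A$ is a torus, so there is a chain $A=A_m\subseteq\cdots\subseteq A_0=\bbT$ in which every $A_{j-1}/A_j$ is a circle. By Lemma~\ref{lem:family} and Proposition~\ref{prop:ascent}, applied $m$ times, $\scT(A)$ is bistratified. Conjugate subgroups give equivalent categories, so the same holds for every conjugate of $A$.

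Now let $G$ be arbitrary. The compact $G$-manifold $U/\bbT$ admits a finite $G$-CW structure \cite{Ill}. Let $G/L_1,\dots,G/L_r$ be the orbit types of its cells. Each $L_i$ is conjugate in $U$ to a subgroup of $\bbT$, so each $\scT(L_i)$ is bistratified. In $\scT(G)$ we have
\[
1\in\thick(1^{U/\bbT})\subseteq\thick(\Coind_{L_1}^G1,\dots,\Coind_{L_r}^G1).
\]
Theorem~\ref{thm:descent}, applied to the functors $\Res^G_{L_i}$, completes the proof.
\end{proof}

\section{Equivariant \texorpdfstring{$K$}{K}-theory}\label{sec:K}

We use the commutative models of $\KO_G\to\KU_G$, compatible with restriction, from \cite{Joa}; see also \cite[\S\S 8--9]{MNN}.

\begin{proof}[Proof of Theorem A]
Embed $G$ in some $U=U(n)$, and consider the genuine case with $R=\KU_U$. We check the hypotheses of Theorem~\ref{thm:tori}, following \cite[\S 8]{MNN}.

Every orbit $\bbT/A$ is a product of unit circles $S(\chi)$ of characters $\chi$ of $\bbT$. By Bott periodicity, $1^{S(\chi)}$ is the cone of an endomorphism of $1$, namely the Euler class of $\chi$. Hence $\scT(\bbT)$ is generated by $1$. Its coefficient ring
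\[
R(\bbT)[\beta^{\pm1}]=\mathbb Z[t_1^{\pm1},\dots,t_n^{\pm1},\beta^{\pm1}]
\]
is even and regular, so $\scT(\bbT)$ is bistratified by Proposition~\ref{prop:regular}.

The projective bundle theorem \cite[Proposition 3.9]{SegK}, applied repeatedly, gives classes in $K_U(U/\bbT)$ that restrict to a basis of $K_H^*(U/\bbT)$ over $K_H^*$ for every $H$. Thus $1^{U/\bbT}$ is a sum of $n!$ copies of $1$. By Theorem~\ref{thm:tori}, the category of $\KU_G$-modules is bistratified.

For the real case, let $f^*$ be base change along $\KO_G\to\KU_G$, and put $S=\pi_*^G\KO_G$. The equivariant form of Wood's theorem \cite[Theorem 9.8]{MNN} says that $f_*1\cong1\kos\eta$. As $\eta$ is nilpotent, $1\in\thick(f_*1)$.

The ring $R(G)$ is finitely generated \cite{SegR}. Each $x\in R(G)$ is a root of the polynomial $t^2-(x+\bar x)t+x\bar x$, whose coefficients come from $RO(G)$. Also, $\beta^4$ comes from $S$. So the noetherian ring $R(G)[\beta^{\pm1}]$ is finite over the image of $S$. By the Eakin--Nagata theorem this image is noetherian, so $R(G)[\beta^{\pm1}]$ is a noetherian $S$-module.

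Let $c$ be a compact $\KO_G$-module. Then $H^*(c\ot f_*1)=H^*(f^*c)$ is a noetherian $S$-module. Since $c\in\thick(c\ot f_*1)$, so is $H^*(c)$. The category of $\KO_G$-modules is therefore noetherian, and it is bistratified by Theorem~\ref{thm:descent}.

Both coefficient rings contain a unit of positive degree. Their homogeneous primes thus correspond to the primes of their degree zero parts, $R(G)$ and $RO(G)$. The remaining assertions follow from Remark~\ref{rem:consequences}.
\end{proof}

\section{Representations over ring spectra}\label{sec:rep}

Fix $X=Z_{hG}$ as in Theorem~B and an embedding $G\subseteq U=U(n)$. The fibre of $X\to BU$ is $U\times_GZ$, which has the homotopy type of a finite complex. Consequently, the pushforward $\Rep(X,R)\to\Rep(BU,R)$ preserves compact objects. We will use that objects of $\Rep(X,R)$ are the same as exact contravariant functors from $\Fun(X,\Perf R)$ to spectra.

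\subsection{Regular ring spectra}

\begin{lem}\label{lem:fg}
Suppose that $\pi_*R$ is even and noetherian, and let $H$ be $\bbT$ or $U$. Then $\Rep(BH,R)$ is noetherian. Moreover, $H^*(c)$ is finitely generated over $R^*(BU)$ for every compact $c\in\Rep(X,R)$, so $\Rep(X,R)$ is noetherian.
\end{lem}

\begin{proof}
Write $H^*(BH,\mathbb Z)=\mathbb Z[x_1,\dots,x_n]$. The Atiyah--Hirzebruch spectral sequence for $R$ collapses, and $R^*(BH)=R^*[[x_1,\dots,x_n]]$ is noetherian.

Let $c\in\Rep(BH,R)$ be compact, with fibre $c_e\in\Perf R$. As $BH$ is simply connected, the spectral sequence for $H^*(c)$ has $E_2$-page $\pi_*(c_e)[x_1,\dots,x_n]$. This is a noetherian module over the ring of permanent cycles $R^*[x_1,\dots,x_n]$. The submodules of boundaries therefore stabilize, so the spectral sequence degenerates at a finite page and converges strongly. Thus $H^*(c)$ has a complete separated filtration with finitely generated associated graded module, and so it is finitely generated.

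The assertion about $X$ follows by pushing forward to $BU$.
\end{proof}

\begin{prop}\label{prop:Ba}
If $\pi_*R$ is even, noetherian and regular, then $\Rep(X,R)$ is bistratified.
\end{prop}

\begin{proof}
Put $A=R^{B\bbT}$. Then $\pi_*A=R^*[[x_1,\dots,x_n]]$, where $x_i$ is the Euler class of the $i$th coordinate character. This ring is even, noetherian and regular.

We claim that $\Rep(B\bbT,R)$ is generated by $1$. Let $c$ be compact. The $A$-module $M=c^{h\bbT}$ has finitely generated homotopy by Lemma~\ref{lem:fg}, so it is perfect by regularity. Hence $M\ot_A1\in\thick(1)$, and the cone $d$ of the counit $M\ot_A1\to c$ is compact with $H^*(d)=0$. By the Thom isomorphism, the free orbit satisfies $1^\bbT\cong1\kos x_1\ot\cdots\ot1\kos x_n$. So $\pi_*(d_e)=H^*(d\ot1^\bbT)=0$. Thus $d=0$, proving the claim.

By Proposition~\ref{prop:regular}, $\Rep(B\bbT,R)$ is bistratified. By the Leray--Hirsch theorem for $B\bbT\to BU$, the object $1^{U/\bbT}$ is a sum of $n!$ suspensions of $1$. So $\Rep(BL,R)$ is bistratified for every $L\subseteq U$, by Theorem~\ref{thm:tori}.

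Each cell $G/L_i\times D^{d_i}$ of $Z$ gives a map $f_i\colon BL_i\to X$. For a subcomplex $Z'\subseteq Z$, consider the object of $\Rep(X,R)$ that sends $c$ to the spectrum of maps from $c$ to $R$ over $Z'_{hG}$. It is $0$ for $Z'=\varnothing$ and $1$ for $Z'=Z$. Attaching the $i$th cell changes it by an extension with fibre $\Sigma^{-d_i}f_{i*}1$. Hence $1$ lies in the thick subcategory generated by the objects $f_{i*}1$. Lemma~\ref{lem:fg} supplies the finiteness hypotheses of Theorem~\ref{thm:descent}, and the result follows.
\end{proof}

\subsection{Noetherian rings}

\begin{prop}\label{prop:Bb}
If $R$ is a commutative noetherian ring, then $\Rep(X,R)$ is bistratified.
\end{prop}

\begin{proof}
The category is noetherian by Lemma~\ref{lem:fg}. Let $\mfp$ be a prime of $H^*(X,R)$, let $\mfr$ be its contraction to $R$, and let $k$ be the residue field at $\mfr$. We apply Theorem~\ref{thm:descent} to the base change $f^*\colon\Rep(X,R)\to\Rep(X,k)$.

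The target is bistratified by Proposition~\ref{prop:Ba}. The ring $H^*(X,k)$ is finite over $H^*(BU,k)$, which is a quotient of $H^*(BU,R)_\mfr$. So condition (a) holds.

For $M\in\mathrm D(R)$, let $\underline M\in\Rep(X,R)$ send $c$ to the spectrum of maps from $c$ to the constant local system $M$. The functor $M\mapsto\underline M$ is exact, and $\underline k=f_*1$. Let $Q$ be the Koszul complex on generators of $\mfr$. Then $Q_\mfr$ has homology of finite length over $R_\mfr$, so $\underline{Q_\mfr}\in\thick(f_*1)$.

The space $X$ has a CW model with finite skeleta. Its cohomology with coefficients in a bounded complex therefore commutes with localization. Hence $\underline{Q_\mfr}$ is the localization of $\underline Q=1\kos\mfr$ at $\mfr$. Since the elements of $\mfr$ act nilpotently on $K(\mfp)$, we obtain
\[
K(\mfp)\in\thick(\underline{Q_\mfr}\ot K(\mfp))\subseteq\thick(f_*1\ot K(\mfp)).
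\]
This is condition (b).
\end{proof}

\subsection{Real \texorpdfstring{$K$}{K}-theory and topological modular forms}

\begin{defn}\label{defn:virt}
A commutative ring spectrum $R$ is \emph{virtually regular} if $\pi_*R$ is noetherian and there is a commutative $R$-algebra $R'$ such that:
\begin{enumerate}[\rm(a)]
\item $\pi_*R'$ is even, noetherian and regular;
\item $R'\simeq R\ot F$ as $R$-modules, for a non-zero finite spectrum $F$ with only even cells.
\end{enumerate}
If $R$ is $p$-local, we allow $F$ to be a $p$-local finite spectrum.
\end{defn}

\begin{ex}
By Wood's theorem, $\mathrm{ko}$ and $\KO$ are virtually regular, with $R'=\mathrm{ku}$ and $R'=\KU$. So is $\tmf_{(p)}$: take $R'=\tmf_1(3)_{(2)}$ for $p=2$, $R'=\tmf_1(2)_{(3)}$ for $p=3$, and $R'=R$ otherwise. See \cite{MatT} for the complexes $F$ and \cite{BR} for the ring $\pi_*\tmf$.
\end{ex}

\begin{lem}\label{lem:virt}
If $R$ is virtually regular, then $R'^*(BU)$ is a noetherian $R^*(BU)$-module.
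\end{lem}

\begin{proof}
Put $A=R^{BU}$ and $B=R'^{BU}\simeq A\ot F$, and write $\pi_*B=R'^*[[c_1,\dots,c_n]]$. Let $d$ be the number of cells of $F$.

As $\pi_*B$ is even, $\pi_*(B\ot_AB)=\pi_*(B\ot F)$ is free of rank $d$ over $\pi_*B$. These two rings thus form a finite free Hopf algebroid. The characteristic polynomial of multiplication by the right unit $\eta_R(c_i)$ has invariant coefficients and has $c_i$ as a root; this is the standard norm argument \cite[Expos\'e V, Th\'eor\`eme 4.1]{SGA}. Let $v_1,\dots,v_m$ be the non-leading coefficients of these $n$ polynomials. They vanish on the base point of $BU$, since the $c_i$ do.

We next lift powers of the $v_j$ to $\pi_*A$. By the thick subcategory theorem \cite{HS}, the sphere (localized at $p$, if $F$ is) lies in $\thick(F)$. So $A\in\thick(B)$ in $A$-modules. The multiplicative descent spectral sequence of $A\to B$ therefore converges to $\pi_*A$ and has a horizontal vanishing line at a finite page \cite[Corollary 4.4]{MatG}.

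The zero line of its $E_2$-page is the ring of invariants. The other lines are killed by $d$. Indeed, the trace $B\to A$ sends the unit to the Euler characteristic $d$ of $F$, and so it gives a null-homotopy of multiplication by $d$ on the augmented Amitsur complex. By the Leibniz rule, if an invariant $v$ survives to $E_r$, then $v^d$ survives to $E_{r+1}$. Hence some power of each $v_j$ lifts to an element $b_j\in\pi_*A$.

The value of $b_j$ at the base point maps to zero in $\pi_*R'$. After subtracting it, we may assume that $b_j$ vanishes at the base point. Then $b_j$ is nilpotent on each finite skeleton of $BU$, so $A$ and $B$ are complete at the ideal $J=(b_1,\dots,b_m)$. Thus $\pi_*A$ and $\pi_*B$ are derived $J$-complete.

Each $c_i$ is nilpotent modulo $J\pi_*B$, and $\pi_*R'$ is finite over $\pi_*R$. So $\pi_*B/J\pi_*B$ is finite over $\pi_*R$. By Nakayama's lemma for derived complete modules, $\pi_*B$ is finite over $\pi_*A$. The image of $\pi_*A$ in $\pi_*B$ is then noetherian by the Eakin--Nagata theorem, and the lemma follows.
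\end{proof}

\begin{prop}\label{prop:Bc}
If $R$ is virtually regular, then $\Rep(X,R)$ is bistratified.
\end{prop}

\begin{proof}
Let $f^*\colon\Rep(X,R)\to\Rep(X,R')$ be base change. Its target is bistratified by Proposition~\ref{prop:Ba}. We have $f_*1\cong1\ot F$, so $1\in\thick(f_*1)$.

Let $c$ be compact. By Lemmas~\ref{lem:fg} and~\ref{lem:virt}, $H^*(c\ot f_*1)=H^*(f^*c)$ is a noetherian $R^*(BU)$-module. Since $c\in\thick(c\ot f_*1)$, so is $H^*(c)$. Hence $\Rep(X,R)$ is noetherian and $R'^*(X)$ is finite over $R^*(X)$. Now apply Theorem~\ref{thm:descent}.
\end{proof}

\begin{proof}[Proof of Theorem B]
The three cases are Propositions~\ref{prop:Ba}, \ref{prop:Bb} and~\ref{prop:Bc}. The assertion about $R^X$ follows from Corollary~\ref{cor:sub}.
\end{proof}

\begin{ex}
Let $R$ be as in Theorem~B.
\begin{enumerate}[\rm(a)]
\item The category of modules over the Borel-equivariant ring spectrum $F(EG_+,R)$ in genuine $G$-spectra is the localizing subcategory of $\Rep(BG,R)$ generated by the objects $1^{G/H}$. It is bistratified by Corollary~\ref{cor:sub}. When $R$ is a Lubin--Tate theory, this extends the stratification theorem of \cite{BCHNP} to all compact Lie groups.
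\item Let $\Gamma$ be a virtually torsion-free discrete group with a cocompact classifying space for proper actions $\underline E\Gamma$, such as an arithmetic group or a mapping class group. Choose a torsion-free normal subgroup $\Gamma_0$ of finite index. Then $B\Gamma$ is the Borel construction of the finite $\Gamma/\Gamma_0$-complex $\underline E\Gamma/\Gamma_0$. Hence $\Rep(B\Gamma,R)$ and $\Mod(R^{B\Gamma})$ are stratified and costratified by $R^*(B\Gamma)$.
\end{enumerate}
\end{ex}

\end{document}
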